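\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\partial}

\begin{document}

\title[Huygens operators in Minkowski space]{A Darboux characterization theorem for Huygens operators in Minkowski space}
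\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chalykh, Feigin and Veselov conjectured that every potential with a terminating Hadamard expansion comes from a locus configuration of hyperplanes. We deduce this from a stronger theorem, which solves Hadamard's problem for the operators $\Box+u$ on Minkowski space of any dimension $n$, where $u$ is an arbitrary smooth function of space and time. Huygens' principle holds if and only if $n$ is even and $u$ is a conformal image of the potential of a locus configuration of length at most $(n-4)/2$. In particular $u$ is rational. In suitable complex conformal coordinates it depends on at most $(n-4)/2$ variables, and $\Box+u$ is a Darboux transform of the free wave operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Darboux transformations produce new solvable operators from classical ones, and a basic problem is to decide when they produce all of them. In one variable there are several theorems of this kind. Duistermaat and Gr\"unbaum \cite{DG} and Oblomkov \cite{Ob} characterized Darboux transforms by trivial monodromy. Garc\'ia-Ferrero, G\'omez-Ullate and Milson \cite{GGM} extended Bochner's theorem by proving that every exceptional operator is \emph{Darboux connected} to a classical one, that is, intertwined with it by a differential operator. They also observed that its poles are constrained by the analogue of the locus equations of \cite{CFV}.

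In several variables the same circle of ideas leads to a much older question. Hadamard \cite{Ha} asked which second-order hyperbolic operators satisfy \emph{Huygens' principle}, meaning that the fundamental solution is supported on the light cone. The dimension $n$ must be even and at least $4$. We consider the operators $\Box+u$ on Minkowski space. For $n=4$ only $u=0$ occurs \cite{Ma}. Stellmacher \cite{St} found non-trivial examples for $n\ge6$. Lagnese and Stellmacher \cite{LS,La} solved the problem for potentials of one variable: the answer consists of iterated Darboux transforms of $u=0$ (see also \cite{Il}). Berest and Veselov \cite{BV1} discovered that Calogero--Moser potentials with integer parameters are Huygens potentials. Further examples were found in \cite{BL,CFV}, and Berest \cite{Be1} settled the case of homogeneous potentials of two variables. Surveys are given in \cite{Gu,Be2}.

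These examples were unified by Chalykh, Feigin and Veselov \cite{CFV}. Let $\cA$ be a finite set of pairwise non-proportional vectors in a complex Euclidean space, with $\alpha^2\neq0$ and with multiplicities $m_\alpha\in\{1,2,\dots\}$. Set
\[
u_\cA(Y)=\sum_{\alpha\in\cA}\frac{m_\alpha(m_\alpha+1)\,\alpha^2}{(\alpha\cdot Y)^2}.
\]
One calls $\cA$ a \emph{locus configuration} if, for all $\alpha\in\cA$ and $1\le r\le m_\alpha$,
\begin{equation}\label{eq:locus}
\sum_{\beta\ne\alpha}\frac{m_\beta(m_\beta+1)\,\beta^2\,(\alpha\cdot\beta)^{2r-1}}{(\beta\cdot Y)^{2r+1}}=0
\quad\text{on the mirror }\alpha\cdot Y=0.
\end{equation}
These equations express trivial monodromy. Affine locus configurations are defined in the same way, with $\beta\cdot Y+c_\beta$ in place of $\beta\cdot Y$. Only finitely many Hadamard coefficients $U_\nu$ of a locus potential are non-zero. We call the largest $\nu$ with $U_\nu\ne0$ the \emph{length} of $\cA$. It is at most $\sum m_\alpha$.

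\begin{conj}[Chalykh, Feigin, Veselov 1999]\label{conj}
Every potential whose sequence of Hadamard coefficients terminates is the potential of an affine locus configuration.
\end{conj}

This was proved in \cite{CFV} under the assumption that all Hadamard coefficients are rational, building on \cite{BV2}. Termination is stronger than Huygens' principle, which only requires one coefficient to vanish on the light cone. The two conditions agree when $u$ is invariant under a translation. For a general time-dependent potential there is no reason in advance to expect termination, or even analyticity. The poles also need not be hyperplanes, because Huygens' principle is conformally invariant.

To state the result, embed Minkowski space in complex Euclidean space $\C^n$, so that $\Box=-\Delta$. Give $\C^{n+2}$ the quadratic form $(x,\mu,\nu)^2=x^2+2\mu\nu$, and let $\hat x=(x,1,-x^2/2)$.

\begin{thm}\label{thm:main}
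Let $n=2M+4$, and let $u$ be a smooth function on a connected open subset of $n$-dimensional Minkowski space. Then $\Box+u$ satisfies Huygens' principle if and only if
\begin{equation}\label{eq:main}
u(x)=u_\cA(\hat x)
\end{equation}
for a locus configuration $\cA\subset\C^{n+2}$ of length at most $M$. In that case $\cA$ spans a space of dimension at most $M$. A complex conformal transformation takes $u$ to a homogeneous locus potential in at most $M$ variables, and the transformed operator is Darboux connected to $\Box$.
\end{thm}

No symmetry, analyticity or reality is assumed. Conjecture \ref{conj} is a consequence. The theorem reduces Hadamard's problem for $\Box+u$ to the algebraic equations \eqref{eq:locus}. We do not list the solutions of these equations, and we do not treat first-order terms or curved metrics.

For exceptional operators, rationality of the coefficients is an immediate consequence of the existence of polynomial eigenfunctions \cite{GGM}. Here it is the main difficulty, and we prove it by a Galois argument.

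In Section \ref{sec:link} we conjugate $u$ by a differential field automorphism that fixes all functions constant on null lines. We show that $u$ and its conjugate are related by a canonical pseudo-differential Darboux transformation. Being canonical, it has a symbol that is rational in the momentum. In Section \ref{sec:div} we study the possible poles of this symbol. They are rigid, with one exception that involves arbitrary functions. The exception is excluded in Section \ref{sec:poles}. In Section \ref{sec:rat} we conclude that $u$ has finitely many conjugates, and then that it has only one. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Let $L=-\Delta+u$ with $u$ holomorphic on an open subset of $\C^n$, and let $\gamma=(x-\xi)^2$. The \emph{Hadamard coefficients} $U_\nu(x,\xi)$ are the solutions, regular on the diagonal, of
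\begin{equation}\label{eq:transport}
U_0=1,\qquad (x-\xi)\cdot\nabla_xU_\nu+\nu U_\nu=-L_xU_{\nu-1}.
\end{equation}
The formal heat kernel is $t^{-n/2}e^{-\gamma/4t}\sum t^\nu U_\nu$. Its integral in $t$ is Hadamard's elementary solution $\Phi$. For $n=2M+4$, the coefficient of $\log\gamma$ in $\Phi$ is a constant multiple of
\[
W=\sum_{j\ge0}\frac{(-\gamma/4)^j}{j!}\,U_{M+1+j}.
\]
Hadamard's criterion \cite{Ha,Gu} states that Huygens' principle holds if and only if $U_{M+1}=0$ on $\gamma=0$. This is valid for smooth potentials. For holomorphic ones it is equivalent to $W=0$.

\begin{definition}
Expanding the condition $U_{M+1}|_{\gamma=0}=0$ at the diagonal gives an infinite system (H) of polynomial differential equations for $u$, with constant coefficients. A solution of (H), in any differential field, is a \emph{Huygens potential}.
\end{definition}

By \eqref{eq:transport}, the first of these equations has the form
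\begin{equation}\label{eq:diag}
\frac{(-u)^{M+1}}{(M+1)!}+\bigl(\text{terms of degree}\le M\text{ in $u$ and its derivatives}\bigr)=0 .
\end{equation}
If $M=0$ this says $u=0$. From now on $M\ge1$, so $n\ge6$.

The group $O(n+2)$ acts conformally on $\C^n$. Regard $u(x)$ as the value at $\hat x$ of a function of degree $-2$ on the null cone of $\C^{n+2}$. Then $L$ and $\Phi$ are covariant up to multiplication by functions, so Huygens potentials go to Huygens potentials. Along a null line with affine parameter $s$, the form $u\,ds$ is invariant.

We shall use the following known results.

\begin{enumerate}
\item[(A)] A holomorphic function that is rational, respectively algebraic, in each variable separately is rational, respectively algebraic \cite[Ch.~IX]{BM}. The same therefore holds for a function with this property along an open set of lines, or of null lines.
\item[(B)] A finitely generated differential field over $\Q$, with $n$ commuting derivations, embeds in the field of meromorphic functions on a domain in $\C^n$ \cite{Se}.
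\item[(C)] A linear first-order system whose symbol is injective at every non-zero complex covector has a finite-dimensional space of solutions. Indeed, by the Nullstellensatz all derivatives of some order are expressed through lower ones. This holds over any algebraically closed differential field.
\item[(D)] Let $\cA$ be a locus configuration, with Baker--Akhiezer function $\psi(x,k)=e^{k\cdot x}\sum\psi_\nu(x,k)$. The sum is finite. Each $\psi_\nu$ is rational, symmetric, homogeneous of degree $-\nu$ in each argument, and has poles only on the mirrors. One has $U_\nu=2^\nu\psi_\nu$, and $-\Delta+u_\cA$ is Darboux connected to $-\Delta$ \cite[Theorems 2.3, 3.1 and \S6]{CFV}.
\end{enumerate}

A hypersurface $z=0$ is \emph{characteristic} if $(\nabla z)^2=0$ on it. It is \emph{umbilic} if the Hessian of $z$ vanishes on its null tangent vectors. The next lemma is classical. We include the proof to cover the characteristic case.

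\begin{lem}\label{lem:umb}
An umbilic hypersurface in $\C^N$, $N\ge4$, is a piece of a hypersurface $\alpha\cdot\hat x=0$. It is characteristic if and only if $\alpha^2=0$.
\end{lem}

\begin{proof}
Let $\eta$ be a normal field. The hypothesis says that $d\eta\equiv\rho\,dx$ modulo $\eta$, for some function $\rho$. If $\rho=0$ we have a hyperplane. Otherwise rescale $\eta$ so that $\rho=1$. Then $d(x-\eta)=\omega\,\eta$ for a $1$-form $\omega$. Differentiating gives $\omega\wedge dx\equiv0$ modulo $\eta$. Since $dx$ has rank at least $2$ modulo $\eta$, we get $\omega=0$. So $x-\eta$ is a constant point $x_*$, and $(x-x_*)^2$ is constant. Finally, $(\nabla(\alpha\cdot\hat x))^2=\alpha^2$ on $\alpha\cdot\hat x=0$.
\end{proof}

\section{Pseudo-differential Darboux transformations}\label{sec:link}

Fix a null vector $e\in\Q(i)^n$. A function of $k\in\C^n$ is \emph{reduced} if it is invariant under translation along $e$. Linear coordinates $k'$ on $\C^n/\C e$ are coordinates on the cone $k^2=0$, so we identify functions on the cone with reduced functions. Derivatives of reduced functions are reduced. Put
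\[
k^\circ=k-\frac{k^2}{2e\cdot k}\,e,\qquad X=k\cdot\nabla_x,\qquad X^\circ=k^\circ\cdot\nabla_x .
\]

Let $u$ be a Huygens potential, holomorphic near $x_0$, and let $k_0$ be a generic null vector. Let $\cO$ be the field of germs of meromorphic functions of $(x,k')$ at $(x_0,k_0)$. Put
\[
\cC=\{f\in\cO: X^\circ f=0\},\qquad \cB=\cC(x_1).
\]
Thus $\cB$ consists of functions that are rational along null lines. It contains $x$ and $k'$. It is a differential subfield, because $\p_{x_j}$ commutes with $X^\circ$ and $[\p_{k'_j},X^\circ]$ is a combination of the $\p_{x_l}$ with coefficients in $\C(k')$.

Embed $\cO$ in a differentially closed field $\cU$, with derivations $\p_x,\p_{k'}$, that is saturated and homogeneous for sets of the cardinality of the continuum \cite{Ko,Mc}. Let $F\subset\cU$ be a differential subfield of at most that cardinality. We use three standard properties.
\begin{itemize}
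\item An element fixed by all differential automorphisms over $F$ belongs to $F$.
\item An element with at most continuum many conjugates over $F$ is algebraic over $F$.
\item Given two extensions of $F$ of that cardinality, some conjugate of the first is algebraically disjoint from the second over $F$.
\end{itemize}
Let $\cG$ be the group of differential automorphisms of $\cU$ over $\cB$. Let $\cE\subset\cU$ be the algebraically closed field of elements annihilated by all $\p_{k'_j}$. For $\sigma\in\cG$, the conjugate $\sigma u\in\cE$ is again a Huygens potential.

\subsection*{Symbols}
Let $\Psi=\cU[[k^2]][[h]]$, with the product
\[
P\star Q=\sum_\beta\frac{h^{|\beta|}}{\beta!}\,\p_k^\beta P\,\p_x^\beta Q .
\]
Give $k$ and $h$ weight $1$. Homogeneous elements of $\Psi$ are formal pseudo-differential operators, expanded along the null cone, and $h$ records the drop in order. The reduced elements form the subalgebra $\cU[[h]]$.

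The operator $L$ corresponds to $\ell_u=k^2-h^2u$. Every $P$ is uniquely of the form $P^\circ+R\star\ell_u$ with $P^\circ$ reduced. We call $P^\circ$ the reduced form of $P$, and write $\equiv_u$ for congruence modulo $\Psi\star\ell_u$.

Let $s$ be a further variable, of weight $-1$. Define
\[
\Theta=\exp\Bigl(-\frac h{4s}\Delta_k\Bigr),\qquad A=\sum_\nu(hs)^\nu U_\nu(x,x+2sk),\qquad G=\Theta^{-1}A .
\]
With $\xi=x+2sk$ we have $\Theta^{-1}A=e^{hs\Delta_\xi}A$. So $G$ is a power series in $s$ with constant term $1$. Conjugation by $\Theta$ takes $\p_s-2X-h\Delta_x+hu$ to
\[
\p_s-2X-h\bigl(\nabla_x-\tfrac1{2s}\nabla_k\bigr)^2+hu ,
\]
which annihilates $A$ by \eqref{eq:transport}. Hence
\begin{equation}\label{eq:G}
h\,\p_sG=\ell_u\star G-G\star k^2 .
\end{equation}
The product rule for $\Theta$ gives
\begin{equation}\label{eq:action}
\Theta(P\star G)=\sum_\beta\frac{h^{|\beta|}}{\beta!}\,\bigl(\p_k^\beta\Theta P\bigr)\,\bigl(\p_x-\tfrac1{2s}\p_k\bigr)^\beta A .
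\end{equation}
Here $\p_x-\frac1{2s}\p_k$ is the derivative in $x$ at fixed $\xi$. The right side is the amplitude obtained by applying $P$ to the formal heat kernel, with $t=hs$.

\begin{definition}
For $P$ of weight $0$ write $\Theta(P\star G)=\sum h^NF_N$, and set
\[
\Lambda_u(P)=[h^{M+1}]\,e^{-sk^2/h}\,\Theta(P\star G)=\sum_{j\ge0}\frac{(-sk^2)^j}{j!}F_{M+1+j}.
\]
Let $\cT(u)$ be the additive group of those $P$ of weight $0$ for which $\Lambda_u(P)=0$.
\end{definition}

Up to a constant and a power of $s$, $\Lambda_u(P)$ is the coefficient of $\log\gamma$ in $P\Phi$. In particular $1\in\cT(u)$. The construction uses only derivatives of $u$, so $\sigma\cT(u)=\cT(\sigma u)$.

\begin{definition}
Let $u_1,u_2$ be Huygens potentials in a differential field $E$. A \emph{link} from $u_1$ to $u_2$ over $E$ is a pair of reduced symbols $B,B'\in1+hE(k')[[h]]$ of weight $0$ such that
\[
B\in\cT(u_1),\quad B'\in\cT(u_2),\quad \ell_{u_2}\star B\equiv_{u_1}0,\quad \ell_{u_1}\star B'\equiv_{u_2}0,\quad B'\star B=1 .
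\]
We write $B=\sum h^mc_m$ and call $c_1$ the \emph{leading term} of the link.
\end{definition}

Let $K=\sum h^jK_j$ be the wave symbol defined by $K_0=1$ and $2XK_j=LK_{j-1}$, with $K_j=0$ on the hyperplane $x_1=(x_0)_1$ for $j\geq1$. It has weight $0$, and $\ell_u\star K=K\star k^2$. Let $K_j^\circ\in\cO$ be the restriction of $K_j$ to the cone. The main result of this section is the following.

\begin{thm}\label{thm:link}
For every $\sigma\in\cG$ there is a link from $u$ to $\sigma u$ over the differential field $\Q(i)\langle u,\sigma u\rangle$, with leading term
\[
c_\sigma=\sigma K_1^\circ-K_1^\circ .
\]
If $\sigma u=u$, then $\sigma K_j^\circ=K_j^\circ$ for all $j$.
\end{thm}

The point is that the symbol of a link is rational in $k$. We need three lemmas.

\begin{lem}\label{lem:T}
The group $\cT(u)$ contains every $P\equiv_u0$ of weight $0$. It contains no non-zero reduced $P$ divisible by $h^{M+1}$.
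\end{lem}

\begin{proof}
Let $P=R\star\ell_u$, with $R$ of weight $-2$. By \eqref{eq:G}, $P\star G=(h\p_s+k^2)(R\star G)$. Conjugating $h\p_s+k^2$ by $e^{-sk^2/h}\Theta$ gives $\frac hs(s\p_s-k\cdot\p_k-\frac n2)$. On expressions of weight $-2$ this equals $\frac hs(h\p_h-M)$, whose image has no term in $h^{M+1}$.

If $P=h^mp+O(h^{m+1})$ is reduced, with $p\ne0$ and $m>M$, then the lowest term of $\Lambda_u(P)$ in $k^2$ is $(-sk^2)^{m-M-1}p/(m-M-1)!$.
\end{proof}

\begin{lem}\label{lem:rigid}
Suppose that $C\in1+h\Psi$ has weight $0$, commutes with $\ell_u$, and satisfies $\cT(u)\star C=\cT(u)$. Then $C\equiv_u1$.
\end{lem}

\begin{proof}
Let $D$ be the reduced form of $C-1$. Since $1\in\cT(u)$, all powers $(C-1)^{\star j}$ lie in $\cT(u)$. Right multiplication by $C$ preserves $\Psi\star\ell_u$, so $(C-1)^{\star j}\equiv_uD^{\star j}$. By Lemma \ref{lem:T}, $D^{\star(M+1)}=0$. As $\cU$ is a field, $D=0$.
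\end{proof}

\begin{lem}\label{lem:N}
The set $\cN=\cT(u)\star K$ is invariant under $\cG$.
\end{lem}

\begin{proof}
Let $\tau_s=e^{2sX}e^{sh\Delta_x}$. This is the exponential of the derivation $sh^{-1}[k^2,\cdot\,]$, hence an automorphism of the $\star$-product. The series $K\star\tau_s(K^{-1})$ solves \eqref{eq:G} and equals $1$ at $s=0$, so it is $G$. Therefore $Q$ of weight $0$ lies in $\cN$ if and only if
\[
[h^{M+1}]\,e^{-sk^2/h}\,\Theta\bigl(Q\star\tau_s(K^{-1})\bigr)=0 .
\]
The coefficient of each power of $k^2$ in this expression is a \emph{finite} sum
\[
\sum_aD_a(Q)\,s^{j_a}\,e^{2sX^\circ}f_a .
\]
Here $f_a\in\cO$, and the $D_a$ are linear differential operators over $\C(k')$ applied to the coefficients of $Q$.

Multiply by a power of $s$ so that all $j_a\ge0$, and substitute $s=(e^{2sX^\circ}x_1-x_1)/2k^\circ_1$. Choose a $\cC$-basis $g_b$ of the span of the functions $x_1^lf_a$ that occur. The sum becomes $\sum_bD'_b(Q)\,e^{2sX^\circ}g_b$, where the $D'_b$ have coefficients in $\cB$.

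The Wronskian of the $g_b$ with respect to $X^\circ$ is non-zero. So the series $e^{2sX^\circ}g_b$ are linearly independent over $\cU$, and the sum vanishes if and only if all $D'_b(Q)=0$. Thus $\cN$ is defined by differential equations over $\cB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:link}]
Put $S=\sigma K\star K^{-1}$. By Lemma \ref{lem:N},
\begin{equation}\label{eq:S}
\ell_{\sigma u}\star S=S\star\ell_u,\qquad \cT(\sigma u)\star S=\cT(u).
\end{equation}
Let $B$ be the reduced form of $S$ with respect to $u$, and $B'$ that of $S^{-1}$ with respect to $\sigma u$. By \eqref{eq:S} and Lemma \ref{lem:T} they satisfy the first four conditions of a link. Moreover $B'\star B\equiv_uS^{-1}\star S=1$, so $B'\star B=1$.

Let $\rho$ be a differential automorphism of $\cU$ fixing $\Q(i)\langle u,\sigma u\rangle(k')$. Then $\rho S$ also satisfies \eqref{eq:S}. Lemma \ref{lem:rigid}, applied to $S^{-1}\star\rho S$, shows that $\rho B=B$. Hence the coefficients of $B$, and of its inverse $B'$, belong to that field.

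If $\sigma u=u$, then Lemma \ref{lem:rigid} gives $S\equiv_u1$. Hence $\sigma K-K\in\Psi\star\ell_u\star K=\Psi k^2$.
\end{proof}

We record the equations satisfied by a link.

\begin{lem}\label{lem:eqs}
Let $(B,B')$ be a link from $u_1$ to $u_2$.
\begin{enumerate}
\item[(i)] With $\p_e=(e\cdot\nabla_x)/(e\cdot k)$,
\[
2X^\circ B+h\Delta_xB=hu_2B-h(B+h\p_eB)\star u_1 .
\]
In particular $2X^\circ c_1=u_2-u_1$.
\item[(ii)] For $N>M$ and $0\le l\le N$, the function $\Delta_k^lc_{N-l}$ is a finite sum of terms
\[
g\,\p_k^\beta\Delta_k^jc_m,\qquad m+j+|\beta|<N,
\]
where $g$ is a polynomial in $k^\circ$, $1/(e\cdot k)$ and the derivatives of $u_1$.
\item[(iii)] $\Delta_k^Mc_1=0$.
\end{enumerate}
The same holds for $B'$, with $u_1$ and $u_2$ exchanged.
\end{lem}

\begin{proof}
For (i), compute the reduced form of $\ell_{u_2}\star B$, using $2X=2X^\circ+k^2\p_e$ and $Rk^2\equiv_{u_1}h^2R\star u_1$.

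Since $A-1$ is divisible by $hs$, formula \eqref{eq:action} gives
\[
F_N=\sum_l\frac{(-4s)^{-l}}{l!}\Delta_k^lc_{N-l}+\sum_{m+j+|\beta|<N}s^{1-j}g_{mj\beta}\,\p_k^\beta\Delta_k^jc_m .
\]
The $g_{mj\beta}$ are power series in $s$ whose coefficients are polynomial in $k$ and in the derivatives of $u_1$. The coefficient of $(k^2)^{N-M-1}$ in the equation $\Lambda_{u_1}(B)=0$ expresses $F_N|_{k^2=0}$ through derivatives along $e$ of the $F_{N'}$ with $N'<N$. These derivatives act only on the $g_{mj\beta}$, because the $c_m$ are reduced. Comparing powers of $s$ gives (ii).

For $N=M+1$ the equation is $F_{M+1}|_{k^2=0}=0$. The second sum then has no term in $s^{-M}$, which gives (iii).
\end{proof}

\begin{lem}\label{lem:null}
If a reduced rational function of $k$ is annihilated by $\Delta_k^M$ and has a pole along $\eta\cdot k=0$ on the cone, then $\eta^2=0$.
\end{lem}

\begin{proof}
We may assume that $\eta$ is not proportional to $e$. On the cone, the gradient of $\eta\cdot k^\circ$ is $\eta-\frac{\eta\cdot e}{e\cdot k}k$. Its square equals $\eta^2$ along the pole. If $\eta^2\neq0$, each application of $\Delta_k$ raises the order of the pole by exactly two.
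\end{proof}

\section{Invariant divisors}\label{sec:div}

The graded ring $\cR=\cE[k]/(k^2)$ is factorial, since $n\ge5$ \cite[Ex.~II.6.5]{Har}. The derivation $X$ acts on it. By Lemma \ref{lem:eqs}(i), every prime factor $q$ of the denominator of a leading term is \emph{invariant}:
\[
Xq=\theta q,
\]
where $\theta$ is linear in $k$. We regard $\theta$ as a $1$-form.

\begin{definition}
An invariant prime $q$ is \emph{foliated} if $q=\eta\cdot k$ and the $1$-form $\eta$ satisfies $\eta\wedge d\eta=0$.
\end{definition}

Foliated primes depend on arbitrary functions. For instance, $\eta$ can be normal to any one-parameter family of hyperplanes. All other invariant primes are algebraic.

\begin{prop}\label{prop:killing}
Let $q$ be an invariant prime with holomorphic coefficients that is not foliated. Then $q$ is proportional to a polynomial $Q\in\C[x,k]$ with $XQ\equiv0$ modulo $k^2$.
\end{prop}

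We first treat ordinary line complexes in dimension three, where no metric is involved. The argument uses John's operator \cite{Jo} and the classical description of complexes of tangent lines, as in \cite[Ch.~4]{GKZ}.

\begin{lem}\label{lem:3d}
Let $q(x,k)$ be holomorphic in $x\in\Omega\subset\C^3$, and an irreducible homogeneous polynomial in $k\in\C^3$. Suppose that $Xq=\theta q$. Then either $q=\eta\cdot k$ with $\eta\wedge d\eta=0$, or $d\theta=0$.
\end{lem}

\begin{proof}
Normalize one coefficient of $q$ to be $1$. To obtain $d\theta=0$ it suffices to show that the other coefficients are rational. Indeed, $Q=fq$ is then a primitive polynomial for some $f(x)$. It divides $XQ$, which has lower degree in $x$. So $XQ=0$ and $\theta=-d\log f$.

Suppose first that $\nabla_xq\wedge\nabla_kq\not\equiv0$ on $q=0$. The operators $J_{ij}=\p_{x_i}\p_{k_j}-\p_{x_j}\p_{k_i}$ commute with $X$. For suitable $i,j$, the function $g=J_{ij}^2\log q$ has denominator exactly $q^4$, and $Xg=J_{ij}^2\theta=0$. Hence $g(x,\xi-x)=g(\xi,\xi-x)$. The left side is rational in $\xi$, and the right side is rational in $x$. By (A), $g$ is rational, and therefore so is $q$.

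Now suppose that $\nabla_xq=\mu\nabla_kq$ on $q=0$. If $q=\eta\cdot k$, this says that the derivatives of $\eta$ along $\ker\eta$ are proportional to $\eta$. Hence $\eta\wedge d\eta=0$.

It remains to treat the case $\deg q\ge2$. Put $\zeta=\nabla_kq$ and $\delta=\zeta\cdot x$. On $q=0$ we have $\zeta\cdot k=0$ and $\zeta\cdot dk=-\mu\,\zeta\cdot dx$, and so
\[
(k+\mu x)\cdot d\zeta=\mu\,d\delta .
\]
Thus the map $(x,k)\mapsto(\zeta:\delta)\in\mathbb P^3$ has rank at most $2$. For each $x$, its image $\Gamma$ contains a piece of the dual curve of $q(x,\cdot)=0$, lying in the plane $\delta=\zeta\cdot x$. These planes form an open set. So $\Gamma$ is a surface germ with an open set of algebraic plane sections.

Project $\Gamma$ from a general point of one of these planes. It becomes the graph of a function that is algebraic along an open set of lines. By (A), $\Gamma$ lies on an irreducible algebraic surface. By Bertini's theorem the general plane section of that surface is irreducible, so it is the whole dual curve. Hence the curve $q(x,\cdot)=0$ depends rationally on $x$.
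\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:killing}]
Every line in a totally isotropic $3$-space $\Pi$ is null, so Lemma \ref{lem:3d} applies to the factors of $q$ restricted to $x+\Pi$. Such spaces form one irreducible family if $n>6$, and two if $n=6$. We claim that, for general $x$ and general $\Pi$ in one family, no factor is of the first type in that lemma.

If $q=\eta\cdot k$, the claim holds because isotropic trivectors span $\Lambda^3\C^n$.

Let $\deg q\ge2$, and let $Z$ be the irreducible hypersurface $q(x,\cdot)=0$ in the projective quadric $k^2=0$. In each family, the pairs $(k,\Pi)$ with $k\in Z\cap\mathbb P\Pi$ form an irreducible variety. Suppose that, in each family, the general curve $Z\cap\mathbb P\Pi$ contains a line. By irreducibility, for every pair $(k,\Pi)$ it then contains a line through $k$. So every line of the quadric that is tangent to $Z$ at a smooth point lies in $Z$. By Lemma \ref{lem:umb}, applied in a flat chart of the quadric, $Z$ is a hyperplane section. This contradicts $\deg q\geq2$ and proves the claim.

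It follows that $d\theta$ vanishes on all $\Pi$ of one family, hence on all isotropic $2$-planes. So $d\theta=0$, and after rescaling $Xq=0$. By (C), the local solutions of this equation of a given degree in $k$ form a finite-dimensional space. That space is invariant under dilations about the base point, so it consists of polynomials in $x$.
\end{proof}

\begin{prop}\label{prop:finite}
Let $Q\in\cR$ be homogeneous, with $XQ=0$ and with no foliated factor. Then the functions $c=p/Q$ of degree $-1$, with $p\in\cR$ and $Xc\in\cE$, form a finite-dimensional space over the constants of $\cE$.
\end{prop}

\begin{proof}
Let $\cJ=k\wedge\p_k\wedge\p_x$. Its components act on functions on the cone, commute with $X$, and annihilate $\cE$. So the components of $Q^3\cJ c$ are elements of $\cR$ of fixed degree that are annihilated by $X$. By (C) they lie in a finite-dimensional space. It is therefore enough to consider those $c$ with $\cJ c=0$.

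For such $c$, the leading polar term of $\cJ c$ shows that $k\wedge\nabla_kq\wedge\nabla_xq=0$ along each pole $q=0$. So $\nabla_kq\wedge\nabla_xq$ vanishes on every isotropic $3$-space containing $k$. If $q=\eta\cdot k$, then, as in Lemma \ref{lem:3d}, $\eta\wedge d\eta$ vanishes on all isotropic $3$-spaces. Then $q$ is foliated, which is excluded.

Hence $c=p/Q_0$, where $Q_0$ is the product of the non-linear prime factors of $Q$, with multiplicities. Write $XQ_0=\theta Q_0$. Then $p$ satisfies $Xp\equiv\theta p$ modulo $Q_0$. The symbol of this system is $p\mapsto(\zeta\cdot k)p$ modulo $Q_0$. It is injective, because $\deg p<\deg Q_0$ and $Q_0$ has no linear factor. Apply (C).
\end{proof}

\section{The structure theorem for the poles of a link}\label{sec:poles}

\begin{thm}\label{thm:poles}
The denominator of the leading term of a link over a finitely generated differential field has no foliated factor.
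\end{thm}

We devote this section to the proof. Suppose that $c_1$ has a pole along a foliated prime $q=\eta\cdot k$. By (B), we may assume that $u_1$, $u_2$, $\eta$ and all coefficients of $B$ and $B'$ are meromorphic functions on one domain. Locally we may take $q=X\lambda$ for a function $\lambda(x)$. Invariance of $q$ says that the leaves $\lambda=\mathrm{const}$ are umbilic. By Lemmas \ref{lem:eqs}(iii) and \ref{lem:null} they are characteristic.

\subsection*{Choice of coordinates}
For a given leaf, let $\Sigma$ be the set of pairs $(x,k)$ with $x$ on the leaf and $k$ null and tangent to it. The symbols $B,B'$ have countably many polar divisors. So we can choose the leaf in such a way that, near a general point of $\Sigma$:
\begin{itemize}
\item $u_1$ and $u_2$ are regular;
\item the symbols have no pole other than $q=0$;
\item $c_1$ is a negative power of $q$ times a unit.
\end{itemize}

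Links are conformally covariant. Indeed, $\cT(u)$ consists of the operators $P$ for which $P\Phi$ has no logarithm. The calculus of pseudo-differential operators, and their action on conormal singularities, do not depend on coordinates or gauge \cite[\S\S18.1--18.2]{Ho}. Changing coordinates, or changing $e$, and passing again to reduced forms involves only differentiation and multiplication by functions rational in $k$. If the new $e\cdot k$ does not vanish identically on $\Sigma$, the three properties above are preserved.

By Lemma \ref{lem:umb} we may therefore assume that the leaf is a null hyperplane $z=0$, and that $\lambda=0$ on it. Use linear coordinates $(z,\bar z,y)$ in which $\Delta_x=\p_z\p_{\bar z}+\Delta_y$. Let $a,b,\kappa$ be the symbols of $\p_{\bar z},\p_z,\p_y$. Then
\[
k^2=ab+\kappa^2,\qquad 2X=a\p_z+b\p_{\bar z}+2\kappa\cdot\nabla_y,\qquad \Delta_k=4\p_a\p_b+\Delta_\kappa .
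\]
Choose $e$ in the $y$-space. In the coordinates $(x,k')$, the set $\Sigma$ is given by $z=a=0$.

Let $v$ be the order of vanishing along $\Sigma$, and let a bar denote the initial form, which is homogeneous in $(z,a)$. The derivations $\p_z$ and $\p_a$ lower $v$ by at most one. The other coordinate derivations do not lower it.

Write $\lambda=zf+O(z^2)$. The equation $(\nabla\lambda)^2=0$ gives $\p_{\bar z}f=0$. Hence, up to a non-zero factor, $\bar q=a+z\mu$ with $\mu$ independent of $\bar z$ and $b$.

\subsection*{Initial forms}
Write $B'=\sum h^mc'_m$, and put
\[
\omega=\max_{1\le m\le M}\max\{-v(c_m)/m,\ -v(c'_m)/m\}.
\]
Then $\omega\ge1$, because $v(c_1)\le-1$. Both $\p_k$ and $\Delta_k$ lower $v$ by at most one. So Lemma \ref{lem:eqs}(ii), with $l=0$, gives by induction
\[
v(c_N),\ v(c'_N)\ \ge\ -\omega(N-1),\qquad N>M .
\]
Set $v(h)=\omega$. Then $B$ and $B'$ have order $0$. Their initial forms $\bar B$ and $\bar B'$ are \emph{polynomials} in $h$ with constant term $1$, and at least one of them is non-constant.

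\begin{lem}\label{lem:poly}
If $\omega=1$, then $\bar B$ and $\bar B'$ are polynomials in $\bar z$ and $b$.
\end{lem}

\begin{proof}
Let $m\geq1$ and $v(c_m)=-m$. Since $q=0$ is the only pole, the initial form is a finite sum
\[
\bar c_m=\sum_{j\ge0}\beta_j\,z^j\,\bar q^{\,-m-j},
\]
where the $\beta_j$ are functions on $\Sigma$. Apply Lemma \ref{lem:eqs}(ii) with $N=m+l>M$. The terms on the right have order at least $1-N$, so $(\p_a\p_b)^l\bar c_m=0$. As $\p_b\bar q=0$, this gives $\p_b^l\beta_j=0$ for all $j$. Hence $\p_b^M\bar B=0$.

The right side of Lemma \ref{lem:eqs}(i) has positive order. So $\mathsf d\bar B=0$, where
\[
\mathsf d=a\p_z+b\p_{\bar z}+X_y+h\p_z\p_{\bar z},
\]
and $X_y$ is a vector field in $y$ whose coefficients depend only on $\kappa$. We have $[\p_b,\mathsf d]=\p_{\bar z}$, and $\p_{\bar z}$ commutes with $\mathsf d$ and $\p_b$. Therefore
\[
0=\mathsf d^M\p_b^M\bar B=(-1)^MM!\,\p_{\bar z}^M\bar B .
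\]
The argument for $\bar B'$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
In the $\star$-product, each of the pairs $\p_a\otimes\p_{\bar z}$ and $\p_b\otimes\p_z$ lowers $v$ by at most one. The remaining pairs do not lower it. Each pair comes with one factor $h$.

If $\omega>1$, the equation $B'\star B=1$ gives $\bar B'\bar B=1$. This is impossible for polynomials in $h$ that are not both constant.

If $\omega=1$, it gives
\[
\sum_{l,j}\frac{h^{l+j}}{l!\,j!}\,\bigl(\p_a^l\p_b^j\bar B'\bigr)\bigl(\p_{\bar z}^l\p_z^j\bar B\bigr)=1 .
\]
Use Lemma \ref{lem:poly}, and assign degree $2$ to $\bar z$ and $b$ and degree $1$ to $h$. Each term with $l+j>0$ has smaller degree than $\bar B'\bar B$. So the left side has degree $\deg\bar B'+\deg\bar B$. This is positive, since $\bar B$ contains $h\bar c_1\neq0$. We have a contradiction in both cases.
\end{proof}

\section{Rationality of Huygens potentials}\label{sec:rat}

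\begin{thm}\label{thm:rat}
Every holomorphic Huygens potential $u$ is a rational function. Moreover $K_j^\circ\in\cB$ for all $j$.
\end{thm}

\begin{lem}\label{lem:alg}
The function $u$ is algebraic.
\end{lem}

\begin{proof}
Let $\sigma\in\cG$, and let $q$ be a prime factor of the denominator of $c_\sigma$, normalized so that one coefficient is $1$. It is invariant, and by Theorem \ref{thm:poles} it is not foliated.

Choose $\rho\in\cG$ such that $\rho\cO$ is algebraically disjoint from the compositum $\cO\cdot\sigma\cO$ over $\cB$. We have
\[
c_\sigma=c_\rho+\rho(c_{\rho^{-1}\sigma}),
\]
so $q$ is a pole of one of the two summands. By Theorem \ref{thm:link}, its coefficients are algebraic over $\cO\cdot\sigma\cO$, and also over $\cO\cdot\rho\cO$ or over $\sigma\cO\cdot\rho\cO$. By disjointness they are algebraic over $\cO$ or over $\sigma\cO$.

Elements of $\cE$ that are algebraic over $\cO$ are algebraic over the germs of functions of $x$. They can thus be realized as holomorphic functions near a nearby point. Proposition \ref{prop:killing}, applied to $q$ or to $\sigma^{-1}q$, shows that $q$ is proportional to a polynomial over $\C$ that is annihilated by $X$.

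Hence $c_\sigma=p/Q$, where $Q\in\C[x,k]$ satisfies the hypotheses of Proposition \ref{prop:finite}. Fix $Q$. The differences $\sigma u-u=2X^\circ c_\sigma$ then lie in a finite-dimensional space over the constants, with basis $w_1,\dots,w_r$. Substitute $u+\sum t_jw_j$ in \eqref{eq:diag}, and expand in a basis of $\cE$ over its constants. This gives polynomial equations for the $t_j$. They have no solution at infinity, because $(\sum t_jw_j)^{M+1}\ne0$ for $t\neq0$. So they have finitely many solutions.

There are continuum many choices of $Q$. Thus $u$ has at most continuum many conjugates, and is algebraic over $\cB$. It is then algebraic along an open set of null lines, and we conclude by (A).
\end{proof}

\begin{lem}\label{lem:local}
Let a branch of an algebraic Huygens potential have the expansion $u=u_0z^{-r}+\cdots$, with $u_0\neq0$, at a general point of a hypersurface $z=0$.
\begin{enumerate}
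\item[(i)] If the hypersurface is characteristic, then $r\le1$.
\item[(ii)] Otherwise $r\le2$. If $r=2$, then $u_0=m(m+1)(\nabla z)^2$ for an integer $m$ with $1\le m\le M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_*$ be the general point. Take $\xi$ close to $x_*$ on a transversal null line through it, and put $\dot z=(x-\xi)\cdot\nabla z$. Integrating \eqref{eq:transport} along rays from $\xi$ shows that, for $x$ near $x_*$, each $U_\nu$ is a finite sum of terms $z^{\epsilon}(\log z)^j$, $\epsilon\in\Q$, with holomorphic coefficients.

The Laplacian lowers exponents by at most $1$ in the characteristic case, and by at most $2$ otherwise. If $r$ exceeds this bound, then $uU_{\nu-1}$ dominates $\Delta U_{\nu-1}$, and by induction
\[
U_\nu\sim\frac1{\nu!}\Bigl(\frac{u_0\,z^{1-r}}{(r-1)\,\dot z}\Bigr)^{\nu}.
\]
This contradicts the vanishing of $U_{M+1}$ on the null line.

In the non-characteristic case with $r=2$, write $u_0=c\,(\nabla z)^2$. The same induction shows that the coefficient of $z^{-\nu}$ in $U_\nu$, which is the lowest power that can occur, is
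\[
\frac1{\nu!}\Bigl(\frac{(\nabla z)^2}{\dot z}\Bigr)^\nu\prod_{j=0}^{\nu-1}\bigl(c-j(j+1)\bigr).
\]
It must vanish for $\nu=M+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rat}]
Let $\sigma\in\cG$ and $w=\sigma u-u$. By Lemma \ref{lem:alg}, $u$ and $\sigma u$ are branches of one algebraic function. By Theorem \ref{thm:link}, $c_\sigma$ is algebraic in $x$ and rational in $k$.

We claim that every branch of $w$ has order at least $-1$ along every hypersurface $z=0$. Suppose that $w=w_0z^{-r}+\cdots$ with $r>1$. Since $2X^\circ c_\sigma=w$, the leading coefficient of $c_\sigma$ in $z$ is a non-zero multiple of $w_0/(k^\circ\cdot\nabla z)$. It is annihilated by $\Delta_k^M$, so the hypersurface is characteristic by Lemma \ref{lem:null}. But then Lemma \ref{lem:local}(i) bounds the order of both $u$ and $\sigma u$ by $-1$ from below, a contradiction.

After a conformal inversion, the hypersurface at infinity becomes a light cone. So Lemma \ref{lem:local}(i) gives the same bound there.

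A general null line, completed to a projective line, meets all these hypersurfaces transversally at general points. On it, $c_\sigma$ is an algebraic primitive of $\frac12w\,ds$. By the claim it has no poles, so it is constant. Hence $w=0$.

Thus $\cG$ fixes $u$. By Theorem \ref{thm:link} it also fixes every $K_j^\circ$. These functions therefore belong to $\cB$, and $u$ is rational by (A).
\end{proof}

\section{Proof of the Conjecture}\label{sec:proof}

It remains to identify the rational Huygens potentials, and to pass from holomorphic to smooth ones.

\begin{prop}\label{prop:form}
A holomorphic Huygens potential has the form \eqref{eq:main} for a locus configuration $\cA\subset\C^{n+2}$.
\end{prop}

\begin{proof}
\emph{The poles.} We have $2X^\circ K_1^\circ=u$ and $K_1^\circ\in\cB$. So $u\,ds$ has no residues on a general null line, and $u$ has no simple poles. By Lemma \ref{lem:local}, it has no poles on characteristic hypersurfaces, including the one at infinity.

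Near any other pole write $u=f/z^2$, with $f\ne0$. Vanishing of the residue reads $f\ddot z=\dot f\dot z$, where dots denote derivatives along the null line. So the pole is umbilic. By Lemma \ref{lem:umb} it is given by $\alpha\cdot\hat x=0$ with $\alpha^2\ne0$.

Lemma \ref{lem:local}(ii) provides multiplicities $m_\alpha$ such that $u-u_\cA(\hat x)$ has at most simple poles. Each $\alpha\cdot\hat x$ is linear on null lines, so this difference has no residues, and hence no poles. It is a regular function of degree $-2$ on the null cone, and so it vanishes.

\emph{Trivial monodromy.} We adapt the Frobenius argument of \cite[Prop.~3.3]{DG} and \cite[Theorem 2.2]{CFV}. Fix $\alpha\in\cA$ and put $m=m_\alpha$. Choose conformal coordinates $(y,\tilde x)$ in which its mirror is the hyperplane $y=0$, and write
\[
u=\frac{m(m+1)}{y^2}+\sum_{l\ge0}u_l(\tilde x)\,y^l .
\]
By Theorem \ref{thm:rat} in these coordinates, $\psi=e^{k\cdot x/h}\sum h^jK_j^\circ$ is a formal solution of $L\psi=0$ whose coefficients are meromorphic along $y=0$. Here $k$ is null. The recursion $2X^\circ K^\circ_j=LK^\circ_{j-1}$ shows that $K_j^\circ$ has a pole of order $j$ for $j\le m$, and of order at most $m$ for all $j$. Hence
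\[
\psi=e^{\tilde k\cdot\tilde x/h}\sum_{j\ge-m}\psi_jy^j,
\]
where the $\psi_j$ are Laurent series in $h$ and $\psi_{-m}\ne0$. They satisfy
\[
(j+m)(m+1-j)\,\psi_j=(\tilde\nabla+\tilde k/h)^2\psi_{j-2}-\sum_lu_l\,\psi_{j-2-l}.
\]
Put $\varrho=\tilde k^2/h^2$. To leading order in $h$ we get $\psi_{2l-m}\sim a_l\varrho^l\psi_{-m}$, with $a_l>0$ for $l\le m$.

Suppose that $u_{2r-1}$ is the first non-zero odd coefficient, and that $r\le m$. Then $\psi_j=0$ for odd $j+m<2r+1$. For $j=2r+1+2l-m\le m$ we get $\psi_j\sim-b_l\varrho^lu_{2r-1}\psi_{-m}$, where
\[
(j+m)(m+1-j)\,b_l=b_{l-1}+a_l,\qquad b_{-1}=0 .
\]
So these $b_l$ are positive. At $j=m+1$ the recursion gives $0=b_{m-r-1}+a_{m-r}$, which is false. Hence $u_1=u_3=\dots=u_{2m-1}=0$.

\emph{The locus equations.} Let $s_\alpha$ be the reflection in $\alpha^\perp$. We have shown that $u_\cA(Y)-u_\cA(s_\alpha Y)$ vanishes to order $2m+1$ along the mirror, on the cone $Y^2=0$. The coefficient of $(\alpha\cdot Y)^{2r-1}$ in this difference is a non-zero multiple of the left side $f_r$ of \eqref{eq:locus}.

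Suppose that $f_r$ is the first of these that is not identically zero, and that $r\le m$. Then it vanishes on the null cone of $\alpha^\perp$. After collecting terms, $f_r$ is a combination of negative powers of non-proportional linear forms. These forms cut out different divisors on that cone. So $f_r=0$, a contradiction.
\end{proof}

The \emph{rank} of $\cA$ is the dimension of its span. A \emph{flat} of $\cA$ is its intersection with a subspace. Flats of locus configurations are locus configurations, because \eqref{eq:locus} splits according to the planes spanned by $\alpha$ and $\beta$. The coefficients $U_\nu$ are functions of the $\alpha\cdot x$ and $\alpha\cdot\xi$. So the length depends only on $\cA$ inside its span, with the induced form.

\begin{lem}\label{lem:rank}
The length of a locus configuration is at least its rank.
\end{lem}

\begin{proof}
It suffices to show that a proper flat $\cA'$ has smaller length than $\cA$. Use primes for the objects attached to $\cA'$. By (D) and \eqref{eq:transport},
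\[
\xi\cdot\nabla_xU_\nu=L_xU_{\nu-1}.
\]
Let $Y_0$ be orthogonal to $\cA'$ and to no other vector of $\cA$. We claim that
\[
t^\nu U_\nu(Y_0+tx,\xi)\to U'_\nu(x,\xi)\qquad(t\to0).
\]
Assume this for $\nu-1$. Suppose that $U_\nu(Y_0+tx,\xi)-t^{-\nu}U'_\nu(x,\xi)$ has a leading term $t^{-j}f$ with $j\ge\nu$. Then $\xi\cdot\nabla_xf=0$. Also, $f$ is homogeneous of degree $-j<0$ in $x$, with poles only on mirrors. For general $\xi$ this forces $f=0$, which proves the claim.

So the length $N$ of $\cA$ is at least that of $\cA'$. Suppose that they are equal. By symmetry $L_\xi U_N=0$, and in the limit $L_\xi U'_N=0$. Since also $L'_\xi U'_N=0$ and $U'_N\ne0$, we obtain $u_\cA=u_{\cA'}$, which is false.
\end{proof}

\begin{lem}\label{lem:smooth}
A smooth solution of \textup{(H)} on a connected open subset of Minkowski or Euclidean space is rational.
\end{lem}

\begin{proof}
By the Ritt--Raudenbush theorem \cite{Ko}, the radical differential ideal $\mathfrak I$ generated by (H) over $\Q(i)$ is a finite intersection of prime differential ideals. By (B), each of them is the ideal of a meromorphic function. By Theorem \ref{thm:rat}, that function is rational. Let $D$ bound the degrees of the numerators and denominators of these functions.

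For a smooth solution $u$ and a point $a$, let $V(a)$ be the space of pairs of polynomials $(P,P')$, of degree at most $D$, such that $Pu-P'$ vanishes to infinite order at $a$. The condition $V(a)\ne0$ is the vanishing at $a$ of certain minors, which are differential polynomials in $u$. These minors vanish for the rational functions above, so they lie in $\mathfrak I$. Hence $V(a)\neq0$ for every $a$.

On the open set $\Omega_0$ where $\dim V$ is minimal, $V$ is a smooth bundle. Differentiating its defining equations shows that derivatives of sections are sections. So $V$ is locally constant, and $u$ is a rational function on each component of $\Omega_0$.

At a boundary point $a$ of a component, the relation $Pu=P'$ holds to infinite order by continuity. So $u$ has the Taylor series of the same rational function at $a$. Then $V(a)$ is the same space, and $a\in\Omega_0$. By connectedness, the component is the whole domain.
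\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Box+u$ satisfies Huygens' principle. By Hadamard's criterion, Lemma \ref{lem:smooth} and Proposition \ref{prop:form}, $u$ has the form \eqref{eq:main} for a locus configuration $\cA$.

Let $\cA'$ be a flat of rank at most $M+1$, with span $V$. We show that its length is at most $M$. The form on $V^\perp$ has rank at least $n+2-2(M+1)=4$. So we can choose a null vector $Y_0\in V^\perp$ that is not in $V$ and is not orthogonal to any vector of $\cA\setminus\cA'$. Use conformal coordinates with origin at $Y_0$.

As $t\to0$, the Huygens potentials $t^2u(tx)$ converge to the potential of a copy of $\cA'$ in $Y_0^\perp/\C Y_0=\C^n$. The limit is a Huygens potential, and it is invariant under translation along a non-zero vector. Moving $x$ along that vector makes a general pair $(x,\xi)$ null-separated without changing the rational function $U_{M+1}$. Hence $U_{M+1}=0$ identically, as claimed.

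By Lemma \ref{lem:rank}, there is no flat of rank $M+1$. So $\cA$ has rank at most $M$. Taking $\cA'=\cA$ shows that its length is at most $M$.

Conversely, let $\cA$ be a locus configuration of length at most $M$. By Lemma \ref{lem:rank} its rank is at most $M$. The orthogonal complement of its span then contains two null vectors with non-zero product. Use conformal coordinates in which these are the origin and the point at infinity. Then $\cA\subset\C^n$, and \eqref{eq:main} becomes the homogeneous potential $u_\cA(x)$. It satisfies $U_{M+1}=0$, so it is a Huygens potential, and by (D) the operator is Darboux connected to $\Box$. Conformal invariance of (H) and Hadamard's criterion complete the proof.
\end{proof}

\begin{proof}[Proof of Conjecture \ref{conj}]
Let $u$ be a holomorphic potential, or a smooth one on a domain in Minkowski or Euclidean space, whose Hadamard coefficients terminate. Add at least one variable on which $u$ does not depend, so that the dimension is $2M+4$ with $U_{M+1}=0$. Then $u$ is a Huygens potential. By Lemma \ref{lem:smooth} and Proposition \ref{prop:form} it has the form \eqref{eq:main}.

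Its poles are invariant under translation in the added variables. So no $\alpha\cdot\hat x$ contains a term in $x^2$, and $\alpha=(a_\alpha,0,c_\alpha)$, where $a_\alpha$ involves only the original variables. Then $\alpha\cdot\hat x=a_\alpha\cdot x+c_\alpha$ and $\alpha\cdot\beta=a_\alpha\cdot a_\beta$. Equations \eqref{eq:locus} become the affine locus equations.
\end{proof}

\begin{example}
For $n=6$ the theorem allows at most one mirror, of multiplicity one. So every non-zero Huygens potential is $2\alpha^2/(\alpha\cdot\hat x)^2$. This family contains $2/x_1^2$ and $8/(1-x^2)^2$, and consists of the conformal images of Stellmacher's example. For $n=8$, every Huygens potential is conformally equivalent to a homogeneous locus potential in at most two variables.
\end{example}

\end{document}
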